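# Fault-tolerance thresholds for non-Markovian noise from irreducible clusters

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let every gate and measurement of a quantum circuit suffer local noise of strength $\epsilon$: faults add as amplitudes, and all qubits may share a bath with arbitrary memory. We prove that surface codes, and all quantum LDPC codes of at least logarithmic distance, have a constant threshold against such noise. For a stabilizer protocol with $N$ locations and fault distance $D$, minimum-weight decoding fails with probability at most $4N^2(\epsilon/\epsilon_0)^D$ when $\epsilon\le\epsilon_0/4$. Here $\epsilon_0$ depends only on the degree of the decoding graph. We also prove a threshold theorem for universal computation with planar surface codes, matching decoders and polylogarithmic overhead. The proofs resum fault histories in a way that resembles the irreducible-path resummation of Chen and Lucas for operator growth.

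## 1 Introduction

### 1.1 Error Correction Beyond Stochastic Noise

Suppose that a qubit is stored in a surface code of distance $L$, and that every step of the error-correcting circuit is slightly wrong. Can the qubit be protected arbitrarily well by increasing $L$? If faults strike at random, the answer is yes below a constant noise rate [1, 2]. The same holds for general low-density parity-check (LDPC) codes [3, 4].

Physical faults need not be random. An over-rotation, or a coupling to a slow bath, produces a superposition of fault histories, and these interfere. The standard model for this situation is *local noise* [5, 6]. Its only quantitative assumption is that, for every set $R$ of circuit locations,

$$\big\|\text{sum of all histories with a fault at every location of }R\big\|\le\epsilon^{|R|}. \tag{1}$$

For concatenated codes, threshold theorems in this model have been known for twenty years [5, 6, 7]. For the surface code the question has remained open. Simulations with coherent errors indicate a threshold [8], but the analysis of Iverson and Preskill requires rotation angles that shrink with $L$ [9]. Chai and Ng applied the existing proof techniques to surface codes with general noise, and obtained no nonzero threshold [10].

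Three recent works come closest. Christandl, Fawzi and Goswami treat general circuit-level noise using codes of linear distance [11], which excludes the surface code. Han, Zhao, Xu, Wang and Liu prove a threshold against local coherent noise for stabilizer LDPC codes of logarithmic distance, including with minimum-weight decoding [12]. Theirs is a code-capacity threshold, so syndrome extraction is perfect. Tamiya and Koashi prove a positive coherent-error threshold for topological codes [13]. We know of no earlier threshold theorem for surface codes or general LDPC codes in which the whole circuit is faulty and is coupled to a common bath.

### 1.2 Summary of this Paper

This subsection is informal; definitions begin in Section 2.

A history that defeats the surface code has about $L/2$ faults along some path, which suppresses it by $\epsilon^{L/2}$. One must still sum over what happens at the other $N\sim L^3$ locations. For probabilities that sum is one. For amplitudes, the triangle inequality gives $(1+\epsilon)^N$, which swamps the suppression.

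Chen and Lucas met a similar obstacle in bounding operator growth [14]. They sort histories by the *irreducible path* that carries the signal. All other terms in a class are resummed into unitary evolution, which costs nothing. We too fix a small part of each history and resum the rest. The half-faulty paths of the stochastic proof overlap too much to serve as that part: a group of just under $L/2$ faults can be completed by one more fault almost anywhere in a large surrounding region.

Our solution is to make the decoder's guess part of the history. The irreducible objects are the connected components of the faults and the guess *together*. Specifying a component constrains the faults only on that component and its boundary, so all other faults can be resummed. It also constrains the guess, which is a complicated global function of the syndrome. But the syndrome is a measured quantity, so this second constraint is a projector, and it too costs nothing.

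This gives a general bound on clusters (Theorem 4). For any stabilizer protocol whose decoding graph has degree at most $\Delta$, we deduce (Theorem 6)

$$p_{\rm fail}\le 4N^2\left(\frac{\epsilon}{\epsilon_0}\right)^{D},\qquad \epsilon_0=\frac1{(2e^2\Delta)^2}. \tag{2}$$

Pauli noise of rate $p$ has $\epsilon=O(\sqrt p)$, so (2) has the familiar stochastic exponent $p^{D/2}$. Corollary 7 applies the argument to LDPC memories, including the surface code with matching. Theorem 9 extends it to universal computation.

Several ingredients are borrowed. Counting clusters of faults and guesses is the stochastic argument of [3, 4]. Inclusion–exclusion over classes of histories appears in [6, 15]. Proposition 3 is a form of the level reduction of [6], and resembles the weight-enumerator calculus of [16]. The gadgets of Section 4 are standard [1, 19, 20, 21].

## 2 Preparatory Formalism

### 2.1 Circuits and Local Noise

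A circuit has a finite set $\Lambda$ of *locations*: one-qubit preparations, one- and two-qubit gates (including idling), and one-qubit measurements. Operations may depend on earlier outcomes. As in [1, 4], classical processing is noiseless and instantaneous. The list $r$ of all outcomes is the *record*. It is stored in a register, and $\Pi_r$ projects onto its value.

A *Pauli fault* $E$ inserts a Pauli operator after each location, or before it if the location is a measurement. We write Pauli operators additively, modulo phases. The support of $E$ is the set of locations where it is nontrivial, and $|E|$ is the size of the support. Let $K_{r,E}$ be the Kraus operator of branch $r$ of the ideal circuit with $E$ inserted.

The input $|\phi\rangle$ may be entangled with a reference system. Let $\Psi$ be the final state of everything, including a purified bath. Following [6], the noise is *local with strength $\epsilon$* if $\Psi=\sum_{S\subseteq\Lambda}\Psi_S$, where

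$$\Pi_r\Psi_S=\sum_{\operatorname{supp}E\subseteq S}K_{r,E}|\phi\rangle\otimes|r\rangle\otimes|\beta_{r,S,E}\rangle \tag{3}$$

for arbitrary bath vectors $\beta_{r,S,E}$, and

$$\Big\|\sum_{S\supseteq R}\Psi_S\Big\|\le\epsilon^{|R|}\qquad\text{for all }R\subseteq\Lambda. \tag{4}$$

The basic example is known [5, 6]. We include the proof because it is the resummation that underlies all of our bounds.

**Proposition 1.** *Let $H(t)=H_0(t)+\sum_{a\in\Lambda}H_a(t)$, where $H_0$ is the ideal control Hamiltonian plus any bath Hamiltonian. Suppose that $H_a$ acts only during location $a$, on its qubits and the bath, and that $\int\|H_a(t)\|\,dt\le\epsilon$. Then the noise is local with strength $\epsilon$.*

*Proof.* Treat preparations and measurements as instantaneous isometries. Let $\Psi_S$ collect the terms of the Dyson series that contain exactly the couplings $H_a$ with $a\in S$. Expanding in Pauli operators gives (3).

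Sort the terms of $\sum_{S\supseteq R}\Psi_S$ by the time $t_a$ at which each $H_a$, $a\in R$, first appears. The terms in one class sum to the insertions $-iH_a(t_a)$, separated by the evolution generated by

$$H(t)-\sum_{a\in R}\mathbb I(t<t_a)H_a(t),$$

where $\mathbb I$ is the indicator function. This evolution preserves norms. Integrating over the times $t_a$ gives (4). ∎

Two other models are covered. Independent channels within diamond distance $\gamma$ of the ideal operations give $\epsilon=O(\sqrt\gamma)$ [17]. Long-range pair couplings give $\epsilon=O(\sqrt\gamma)$ when the norms of the couplings to any one qubit, multiplied by the gate time, sum to at most $\gamma$ [7].

Every protocol ends with one ideal round of syndrome measurement and correction, which defines its logical output. Those outcomes are included in $r$. Let $\mathcal G$ be the subspace in which the output and reference are in the intended pure state, with everything else arbitrary. The *failure probability* $p_{\rm fail}$ is the squared norm of the component of $\Psi$ orthogonal to $\mathcal G$; it equals one minus the output fidelity. We call $(r,E)$ *correct* if $K_{r,E}|\phi\rangle$ has the intended output or vanishes.

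### 2.2 Weighted Sums of Histories

A function $f(S,r)$ of a subset $S$ of a finite set, and of the record, has a unique expansion $f(S,r)=\sum_{R\subseteq S}\hat f(R,r)$. For $0<x\le1$, define the norm

$$\|f\|_x:=\sum_R x^{|R|}\max_r|\hat f(R,r)|. \tag{5}$$

Multiplying $f$ by a function of $r$ bounded by one does not increase this norm. Inclusion–exclusion gives, for $F\subseteq Z$,

$$\|\mathbb I(S\cap Z=F)\|_x=x^{|F|}(1+x)^{|Z\setminus F|},\qquad \|\mathbb I(S\cap Z\ne\emptyset)\|_x=(1+x)^{|Z|}-1. \tag{6}$$

**Proposition 2.** *Suppose that $f(S,r)=1$ whenever some $E$ supported in $S$ makes $(r,E)$ incorrect. Then $p_{\rm fail}\le\|f\|_\epsilon^2$.*

*Proof.* Put $\Psi[f]=\sum_{S,r}f(S,r)\Pi_r\Psi_S$. By (3), every term of $\Psi-\Psi[f]$ lies in $\mathcal G$. Hence $p_{\rm fail}\le\|\Psi[f]\|^2$. Now

$$\Psi[f]=\sum_R\Big(\sum_r\hat f(R,r)\Pi_r\Big)\sum_{S\supseteq R}\Psi_S .$$

The $\Pi_r$ are mutually orthogonal projectors, so the operator in parentheses has norm at most $\max_r|\hat f(R,r)|$. Apply (4). ∎

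The next result lets us treat composite events as new faults.

**Proposition 3.** *For $a$ in a finite set $A$, let $b_a(S,r)\in\{0,1\}$ depend on $S$ only through $S\cap\Lambda_a$, and let $\|b_a\|_x\le y\le1$. Suppose that each point lies in at most $k$ of the sets $\Lambda_a$. If $f(S,r)=g(\{a:b_a(S,r)=1\},r)$, then*

$$\|f\|_{x^k}\le\|g\|_y. \tag{7}$$

*Proof.* We have $f=\sum_{Q\subseteq A}\hat g(Q,r)\prod_{a\in Q}b_a$. Expand each $b_a$ in the functions $\mathbb I(R_a\subseteq S)$ with $R_a\subseteq\Lambda_a$. A product of these functions is $\mathbb I(\bigcup_aR_a\subseteq S)$, and $k|\bigcup_aR_a|\ge\sum_a|R_a|$. Therefore $\|\prod_{a\in Q}b_a\|_{x^k}\le y^{|Q|}$. Sum over $Q$. ∎

## 3 Stabilizer Protocols

### 3.1 Bounds from Irreducible Clusters

Let $\Gamma$ be a finite graph of degree at most $\Delta$, where $\Delta\ge2$. A *footprint* is an arbitrary map from records $r$ to vertex sets $Y(r)$. Given a vertex set $S$, a *cluster* is a connected component of the subgraph induced on $S\cup Y(r)$. A cluster $X$ is *$\alpha$-dense* if $|X\cap S|\ge\alpha|X|$, where $0<\alpha\le1$.

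**Theorem 4.** *Let $\mathcal X$ be any family of connected vertex sets, and let $b_{\mathcal X}(S,r)$ indicate that some member of $\mathcal X$ is an $\alpha$-dense cluster. For every footprint and every $x\le1/(\Delta+1)$,*

$$\|b_{\mathcal X}\|_x\le\exp\Big[\sum_{X\in\mathcal X}(2e\,x^\alpha)^{|X|}\Big]-1. \tag{8}$$

*Proof.* There are three steps. (*1*) We organize histories by collections of clusters. (*2*) We split each class into a local condition on the faults and a condition on the record. (*3*) We sum over classes.

*Step 1:* Let $\chi_X$ indicate that $X$ is an $\alpha$-dense cluster. Then

$$b_{\mathcal X}=1-\prod_{X\in\mathcal X}(1-\chi_X)=\sum_{\emptyset\ne\mathcal K\subseteq\mathcal X}(-1)^{|\mathcal K|+1}\prod_{X\in\mathcal K}\chi_X. \tag{9}$$

A term vanishes unless the members of $\mathcal K$ are pairwise disjoint and nonadjacent.

*Step 2:* Fix such a $\mathcal K$. Let $U$ be its union, and let $B$ be the set of vertices outside $U$ that are adjacent to $U$. Every member of $\mathcal K$ is a cluster exactly when $S\cup Y(r)$ contains $U$ and avoids $B$. Thus

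$$\prod_{X\in\mathcal K}\chi_X=\sum_F\mathbb I\big(S\cap(U\cup B)=F\big)\;\mathbb I\big(U\setminus F\subseteq Y(r),\ B\cap Y(r)=\emptyset\big), \tag{10}$$

where $F$ runs over the subsets of $U$ with $|F\cap X|\ge\alpha|X|$ for all $X\in\mathcal K$.

The second indicator depends on $r$ alone. There are at most $2^{|U|}$ choices of $F$, each with $|F|\ge\alpha|U|$, and $|U\cup B|\le(\Delta+1)|U|$. By (6),

$$\Big\|\prod_{X\in\mathcal K}\chi_X\Big\|_x\le2^{|U|}x^{\alpha|U|}(1+x)^{(\Delta+1)|U|}\le\prod_{X\in\mathcal K}(2e\,x^\alpha)^{|X|}. \tag{11}$$

*Step 3:* Insert (11) into (9), and extend the sum to all nonempty $\mathcal K$. The result is $\prod_{X\in\mathcal X}\big(1+(2ex^\alpha)^{|X|}\big)-1$, which is bounded by (8). ∎

At most $(e\Delta)^{m-1}$ connected sets of size $m$ contain a given vertex [18]. This gives the form of the bound that we use most often.

**Corollary 5.** *Let $\Gamma$ have $N$ vertices, and suppose that $\kappa:=2e^2\Delta x^\alpha\le\frac12$. The indicator $b$ that some $\alpha$-dense cluster has at least $D$ vertices obeys*

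$$\|b\|_x\le e^{N\kappa^D}-1. \tag{12}$$

*Proof.* The hypothesis implies $x\le1/(\Delta+1)$. The sum in (8) is at most $\frac N{e\Delta}\sum_{m\ge D}\kappa^m\le N\kappa^D$. ∎

### 3.2 A Threshold for Minimum-Weight Decoding

A *stabilizer protocol* is a non-adaptive Clifford circuit with Pauli measurements, together with a set of outcome parities called *detectors*. It has two properties, which are the usual rules of Pauli propagation.

* There is a linear map $\partial$ such that the detectors take the values $\partial E$ whenever $K_{r,E}|\phi\rangle\ne0$.
* The decoder chooses a guess $\hat E(r)$ with the same detector values, and the output is corrected as if $\hat E$ had occurred. The branch then performs the intended logical operation, up to a scalar and a logical Pauli error $\lambda(E+\hat E)$. The map $\lambda$ is linear on $\ker\partial$.

Memory experiments, transversal Clifford circuits and lattice surgery all have this form.

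The *fault distance* $D$ is the least $|E|$ with $\partial E=0$ and $\lambda(E)\ne0$. The *decoding graph* joins two locations if faults at them can flip a common detector. A *minimum-weight decoder* minimizes $|\hat E|$, breaking ties by any fixed rule.

**Theorem 6.** *Consider a stabilizer protocol with $N$ locations, fault distance $D$ and a decoding graph of degree at most $\Delta$. Let $\epsilon_0=(2e^2\Delta)^{-2}$. Under any local noise of strength $\epsilon\le\epsilon_0/4$, minimum-weight decoding obeys*

$$p_{\rm fail}\le4N^2(\epsilon/\epsilon_0)^D. \tag{13}$$

*Proof.* Take $Y(r)=\operatorname{supp}\hat E(r)$. Fix $E$ supported in $S$ with $K_{r,E}|\phi\rangle\ne0$. Write $E_X$ and $\hat E_X$ for the restrictions to a cluster $X$.

Different clusters can flip only disjoint sets of detectors. Since $\partial E=\partial\hat E$, it follows that $\partial E_X=\partial\hat E_X$ for every $X$. Replacing $\hat E_X$ by $E_X$ therefore gives another valid guess. By minimality,

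$$|\hat E_X|\le|E_X|\le|S\cap X|. \tag{14}$$

So every cluster is $\frac12$-dense.

If every cluster has fewer than $D$ vertices, then $\lambda(E_X+\hat E_X)=0$ for each $X$, and $(r,E)$ is correct by linearity. Proposition 2 thus applies to the indicator of Corollary 5, with $\alpha=\frac12$ and $\kappa=\sqrt{\epsilon/\epsilon_0}$.

Put $\eta=N\kappa^D$. If $\eta\le1$, then $p_{\rm fail}\le(e^\eta-1)^2\le4\eta^2$. If $\eta>1$, then (13) is trivial. ∎

### 3.3 Quantum Memories

Consider a stabilizer code on $n$ qubits with distance $d$. Suppose that each check acts on at most $w$ qubits, and that each qubit lies in at most $w$ checks. A *round* is a Clifford circuit of depth at most $w$ that measures each check into its own ancilla. Every LDPC family has such rounds for some constant $w$.

We run $T\ge1$ noisy rounds on an encoded input, followed by the ideal round. If $s_t(g)$ is the outcome of check $g$ in round $t$, the detectors are $\delta_{g,t}=s_t(g)+s_{t-1}(g)$, with $s_0=0$.

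Practical decoders work with elementary errors, which we call *slots*. There are two kinds.

* A *data slot* is an $X$ or a $Z$ error on one qubit just before round $t$. It flips $\delta_{g,t}$ for the checks $g$ that anticommute with it.
* A *measurement slot* is a flip of $s_t(g)$ in a noisy round. It flips $\delta_{g,t}$ and $\delta_{g,t+1}$.

We say that a slot *touches* the detectors it flips. Two slots are adjacent if they touch a common detector.

Commuting a Pauli fault to the end of its round turns it into a set of slots. We call a slot *active* if $S$ contains a location whose faults can produce it. Rounds have bounded depth, so there is a constant $k$ such that each location can produce at most $k$ slots, and each slot arises from at most $k$ locations. By (6) and Proposition 3, any function $g$ of the set of active slots and the record obeys

$$\|g(\text{active slots},r)\|_\epsilon\le\|g\|_y,\qquad y=(1+\epsilon^{1/k})^k-1, \tag{15}$$

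provided that $y\le1$.

Let the decoder choose a smallest set of slots that explains the detectors. For a CSS code, this problem splits into an $X$ sector and a $Z$ sector. For the surface code, each sector is a minimum-weight matching problem [1].

**Corollary 7.** *There are constants $C,k,\epsilon_1>0$, depending only on $w$, such that under any local noise of strength $\epsilon\le\epsilon_1$,*

$$p_{\rm fail}\le C(nT)^2\big(C\epsilon^{1/k}\big)^{d}. \tag{16}$$

*Proof.* The graph of slots has bounded degree and $O(nT)$ vertices. If a set of slots flips no detector, its total data error commutes with all checks, because the last round is ideal. That error is a stabilizer if the set has fewer than $d$ slots.

The proof of Theorem 6 therefore applies with slots in place of locations, active slots in place of $S$, and $D=d$. Apply Corollary 5 at $x=y$, and then (15). Since $y=O(\epsilon^{1/k})$, we obtain (16). ∎

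Thus every LDPC family with $d=\Omega(\log n)$ stores its logical qubits for polynomial time below a constant noise strength. For the surface code, the storage time is exponential in the distance.

## 4 Universal Computation

### 4.1 Planar Patches

A *patch* is a planar surface code of distance $L$, drawn on the grid $\{0,\dots,2L-2\}^2$. Data qubits sit at the points $(i,j)$ with $i+j$ even. There is a $Z$ check at each point with $i$ even and $j$ odd, and an $X$ check at each point with $i$ odd and $j$ even. A check acts on its neighbors in the grid. The logical $\bar Z$ is the product of $Z$ along the row $j=0$, and $\bar X$ is the product of $X$ along the column $i=0$.

To prepare $|\bar\psi\rangle$, we start from a product state $|{\rm init}\rangle$. For $\psi=0$ or $\psi=+$, every qubit starts in $|\psi\rangle$. Any other state is *injected* [19]: the corner $(0,0)$ starts in $|\psi\rangle$, the qubits with $i>j$ start in $|0\rangle$, and the rest start in $|+\rangle$.

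A check is *fixed* if it is a $Z$ check acting only on $|0\rangle$ qubits, or an $X$ check acting only on $|+\rangle$ qubits. For an injection, a $Z$ check that is not fixed has $i\le j+1$, and an $X$ check that is not fixed has $i\ge j+1$. Let $P_\sigma$ project onto the syndrome $\sigma$.

**Proposition 8.** *We have $P_\sigma|{\rm init}\rangle=0$ unless $\sigma$ vanishes on the fixed checks. On such syndromes there is a linear map $\xi$ to Pauli strings with three properties: $\xi(\sigma)$ has syndrome $\sigma$, it commutes with $\bar X$ and $\bar Z$, and $P_\sigma|{\rm init}\rangle\propto\xi(\sigma)|\bar\psi\rangle$.*

*Proof.* The first claim is immediate. To a $Z$ check at $(i,j)$ that is not fixed, assign the $X$ string on $(i,j+1),(i,j+3),\dots,(i,2L-2)$. It flips only that check, avoids the row $j=0$, and acts only on $|+\rangle$ qubits. To an $X$ check that is not fixed, assign the $Z$ string on $(i+1,j),(i+3,j),\dots,(2L-2,j)$, which has the corresponding properties. Extend linearly.

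Since $\xi(\sigma)$ stabilizes $|{\rm init}\rangle$, we have $P_\sigma|{\rm init}\rangle=\xi(\sigma)P_0|{\rm init}\rangle$. For an injection, $\bar X$ and $\bar Z$ act on $|{\rm init}\rangle$ as $X$ and $Z$ act on the corner, so $P_0|{\rm init}\rangle\propto|\bar\psi\rangle$. For $\psi=0$ or $+$, the state $|{\rm init}\rangle$ is stabilized by $\bar Z$ or $\bar X$, and the same conclusion holds. ∎

### 4.2 A Threshold Theorem for Surface Code Computation

**Theorem 9.** *There is a constant $\epsilon_2>0$ with the following property. Let $\mathcal C$ be a circuit of CNOT, Hadamard and $\pi/8$ gates acting on $|0\cdots0\rangle$, with $M$ locations, and let $0<\delta<\frac12$. There is a protocol with $M\operatorname{polylog}(M/\delta)$ locations whose output is the encoded state $\mathcal C|0\cdots0\rangle$, with $p_{\rm fail}\le\delta$ under every local noise of strength at most $\epsilon_2$. It uses patches of distance $L=O(\log(M/\delta))$, transversal operations between patches, and matching decoders.*

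*Proof.* (*1*) We reduce $\mathcal C$ to transversal operations and injections. (*2*) We express the errors of a preparation through its clusters (Lemma 10). (*3*) We do the same for a transversal measurement (Lemma 11). (*4*) We combine the resulting events using Proposition 3. Throughout, $c$ denotes an absolute constant that may change from line to line.

*Step 1:* The *CSS operations* are preparation of $|0\rangle$ and $|+\rangle$, CNOT, Pauli gates, and $X$ and $Z$ measurements. Let $|A_\theta\rangle\propto|0\rangle+e^{i\theta}|1\rangle$. We use the following standard constructions [21].

With CSS operations, three copies of $|A_{\pi/2}\rangle$ implement a Hadamard gate. One copy of $|A_{\pi/4}\rangle$ and one of $|A_{\pi/2}\rangle$ implement a $\pi/8$ gate. Only CNOT and Pauli gates need to be conditioned on outcomes.

For $\theta=\pi/2$ or $\pi/4$, fifteen copies of $|A_\theta\rangle$ can be distilled into one. We encode $|+\rangle$ in the 15-qubit Reed–Muller code, apply the rotation by $-\theta$ transversally, correct errors, and decode. The code has distance three. The output is therefore exactly $|A_\theta\rangle$ if at most one input is replaced by an arbitrary state.

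We obtain each magic state from a 15-ary tree of distillations of height $h$, whose leaves are injections. The copies of $|A_{\pi/2}\rangle$ consumed inside a $\pi/4$ tree come from separate trees of height $h$. The resulting logical circuit has $M'\le Mc^h$ locations.

After each logical location, we teleport every surviving qubit twice, as in Knill's scheme [20].

* First, a fresh $|\bar+\rangle$ patch controls a CNOT onto the data patch, which is then measured in the $Z$ basis. No $X$ error passes from the data to the new patch.
* Second, the data patch controls a CNOT onto a fresh $|\bar0\rangle$ patch, and is then measured in the $X$ basis. No $Z$ error passes from the data to the new patch.

Each teleportation ends with its Pauli correction. All patches are prepared just in time, and all Pauli corrections are ordinary noisy locations.

Hence an error on a prepared patch reaches at most $c$ transversal measurements. Conversely, each measurement receives errors from at most $c$ preparations.

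For Steps 2 and 3, fix $S$, $r$ and a Pauli fault $E$ supported in $S$ with $K_{r,E}|\phi\rangle\ne0$.

*Step 2:* A preparation $p$ starts from $|{\rm init}\rangle$ and runs $L$ rounds. Let $\Gamma_p$ be its graph of slots for rounds $1,\dots,L$, defined as in Section 3.3. Data errors left after round $L$ are handled in Step 3.

The detectors $\delta_{g,t}$ with a given $t$ form a *layer*, for $1\le t\le L+1$. All of them count in defining adjacency. However, layer $L+1$ is hidden from the decoder, and so is $\delta_{g,1}$ whenever $g$ is not fixed.

For a set $u$ of slots, let $\pi(u)$ be its total data error. Let $\partial_tu$ be the set of checks whose detectors it flips in layer $t$. Each measurement slot flips two detectors of the same check. Summing over layers therefore gives

$$\text{syndrome of }\pi(u)=\sum_{t=1}^{L+1}\partial_tu. \tag{17}$$

The decoder finds a smallest set $\hat e$ of slots that explains the visible detectors. This is a matching problem, because each slot touches at most two detectors. It then applies the correction $\pi(\hat e)+\xi(s_1+\partial_1\hat e)$.

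We form the clusters of $\Gamma_p$ from the active slots and the footprint $\hat e$. Let $\mathcal X_p$ be the family of connected sets $X$ that touch a first-layer detector whose check lies in $[0,2|X|]^2$. An injection is *flagged* if some member of $\mathcal X_p$ is a $\frac14$-dense cluster.

**Lemma 10.** *Every cluster of $\Gamma_p$ is $\frac12$-dense. Suppose that all clusters have fewer than $L$ slots. Apart from errors after round $L$, the output is then $\rho_p|\bar\psi'\rangle$, where:*

* *$\psi'=\psi$, unless $p$ is a flagged injection;*
* *$\rho_p=\sum_X\rho_X$ is a sum over the clusters that touch layer $L+1$;*
* *$\rho_X$ acts only on qubits that have a data slot in $X$, and its syndrome lies on checks whose last-layer detectors are touched by $X$.*

*Proof.* Let $e$ be the set of slots produced by $E$. Density follows as in (14).

By Proposition 8, the state after the $L$ rounds is $|\bar\psi\rangle$ with the error $\pi(e)+\xi(\sigma)$, where $\sigma=s_1+\partial_1e$. Put $u=e+\hat e$. After correction, the error is $\sum_X\rho_X$, summed over all clusters, with

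$$\rho_X:=\pi(u_X)+\xi(\partial_1u_X).$$

Clusters touch disjoint sets of detectors, so each $u_X$ flips only hidden ones. By (17), the syndrome of $\rho_X$ is $\partial_{L+1}u_X$.

A cluster that touches both extreme layers contains at least $L$ measurement slots, and is excluded. If $X$ touches layer $L+1$, then $\partial_1u_X=0$ and $\rho_X=\pi(u_X)$. This has the stated properties.

Otherwise $\rho_X$ has zero syndrome, and so acts as a logical Pauli operator. Each cluster lies in one sector, so suppose that $\rho_X$ is of $X$ type. If $\partial_1u_X=0$, then $\rho_X$ has weight less than $L$ and is a stabilizer. This always happens for $\psi=0$, since all $Z$ checks are then fixed. For $\psi=+$, the operator $\bar X$ is harmless.

It remains to consider an injection for which $\rho_X$ anticommutes with $\bar Z$. Then $\partial_1u_X\ne0$, so $X$ touches the first-layer detector of a check $(i,j)$ with $i\le j+1$. Since $\xi$ commutes with $\bar Z$, the cluster also contains a data slot in the row $j=0$. Adjacent slots differ by at most two in each grid coordinate. Hence $j<2|X|$ and $i\le2|X|$, so the injection is flagged.

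Errors of $Z$ type are treated in the same way, with the two coordinates exchanged. ∎

*Step 3:* Consider a transversal $Z$ measurement $b$; $X$ measurements are symmetric. The error $\zeta$ on the measured bits has two parts. The first is the sum of the $X$ parts of some of the $\rho_p$, selected by the record from a fixed list of at most $c$ preparations. The second consists of *direct* errors, which arise after the rounds of those preparations.

The decoder finds a minimum-weight $\hat\zeta$ with the same syndrome as $\zeta$. The decoded logical outcome is right if $\zeta+\hat\zeta$ is a stabilizer.

Build a graph $\Gamma_b$ as follows. Take the $X$ sectors of all preparations on the list, and identify their last-layer detectors check by check. For each qubit position $q$, add one *direct slot* touching the last-layer detectors of the $Z$ checks on $q$. This slot is active if $S$ contains a location that can cause a direct error on that bit. The footprint consists of the guesses $\hat e$ of the listed preparations, together with $\hat\zeta$ on the direct slots. It depends only on $r$.

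**Lemma 11.** *Suppose that all clusters of the listed preparations have fewer than $L$ slots. Then every cluster of $\Gamma_b$ is $\frac14$-dense. If these clusters also have fewer than $L$ slots, the decoded outcome is right.*

*Proof.* A cluster $Z$ of $\Gamma_b$ is a union of preparation clusters and direct slots. Suppose that it contains $a$ active preparation slots and $a'$ active direct slots. By Lemma 10, it contains at most $2a$ preparation slots in all.

Let $\zeta_Z$ be the sum of the direct errors in $Z$ and the contributing errors $\rho_X$ with $X\subseteq Z$. Then $\zeta=\sum_Z\zeta_Z$ and $|\zeta_Z|\le2a+a'$.

The syndromes of $\zeta_Z$ and of the restriction $\hat\zeta_Z$ lie on last-layer detectors touched by $Z$. Different clusters touch disjoint sets of detectors, so these two syndromes agree. Minimality gives $|\hat\zeta_Z|\le|\zeta_Z|$, and thus

$$|Z|\le2a+a'+|\hat\zeta_Z|\le4(a+a').$$

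Finally, $\zeta_Z+\hat\zeta_Z$ has zero syndrome and weight at most $|Z|$. It is a stabilizer when $|Z|<L$. ∎

The final ideal correction of an output patch is analyzed in the same way, with one graph $\Gamma_b$ for each sector.

*Step 4:* Call a leaf of a distillation tree *bad* if it is flagged. Call an internal node *bad* if at least two of its children are bad. Let $f$ indicate that at least one of the following events occurs:

* some $\Gamma_p$ or $\Gamma_b$ has a $\frac14$-dense cluster with at least $L$ slots;
* the root of some tree is bad.

Suppose that $f=0$. By Lemmas 10 and 11, all clusters have fewer than $L$ slots. By induction in time, the branch $(r,E)$ then simulates a branch of the logical circuit, with errors only on flagged injections. No root is bad, so every fully distilled state is exact and $(r,E)$ is correct. Proposition 2 therefore applies to $f$.

We first bound $f$ as a function of the active slots. All of our graphs have at most $cL^3$ vertices, and their degrees are bounded by an absolute constant $\Delta$. Put $\kappa=2e^2\Delta x^{1/4}$. A first-layer detector is touched by at most five slots, so $\mathcal X_p$ has at most $5(2m+1)^2(e\Delta)^{m-1}$ members of size $m$. By Theorem 4, the indicator of a flag has norm at most

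$$\exp\Big[\sum_{m\ge1}5(2m+1)^2\kappa^m\Big]-1.$$

Fix an absolute constant $x>0$ so small that this is at most $\frac1{240}$, and that $\kappa\le\frac12$.

Let $g$ indicate that at least two of fifteen children are bad. Then $\hat g(Q)=(-1)^{|Q|}(|Q|-1)$ for $|Q|\ge2$, and $\hat g(Q)=0$ otherwise. For $y\le\frac1{240}$,

$$\|g\|_y\le\binom{15}{2}y^2(1+y)^{13}\le120y^2.$$

Different children depend on disjoint sets of slots. Applying Proposition 3 at each level, we find that the indicator of a bad root has $x$-norm at most $2^{-2^h}$. By Corollary 5, each large-cluster event has $x$-norm at most $\exp(cL^32^{-L})-1$.

There are at most $cM'$ of these events, and each slot enters at most $k$ of them, for an absolute constant $k$. Proposition 3 and (6) give

$$\|f\|_{x^k}\le(1+y_*)^{cM'}-1,\qquad y_*=\max\Big\{2^{-2^h},\ \exp(cL^32^{-L})-1\Big\}. \tag{18}$$

Since $M'\le Mc^h$, we can make (18) at most $\sqrt\delta$ with $2^h=O(\log(M/\delta))$ and $L=O(\log(M/\delta))$.

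The protocol has $O(M'L^3)$ locations. Each location is tied to boundedly many slots, and conversely, so (15) holds with an absolute constant. Choose $\epsilon_2$ so that the number $y$ in (15) is at most $x^k$. Proposition 2 then gives $p_{\rm fail}\le\delta$. ∎

The final ideal round is not needed for classical output. A transversal $Z$ readout followed by matching has the same statistics as that round followed by a measurement of $\bar Z$. Its faults count as direct errors. The protocol therefore samples the output distribution of $\mathcal C$ to within total variation distance $\sqrt\delta$.

## 5 Epilogue

The results above establish that the thresholds exist. We close with their limitations, and with some questions that remain.

(*1*) Our constants are far below the thresholds seen in simulations [8]. We counted all connected sets, whereas for matching decoders only self-avoiding paths matter in the stochastic setting [1]. A closer analogue of the irreducible paths of [14] might recover part of this loss.

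(*2*) Theorem 9 uses transversal CNOT gates between patches. Theorem 6 covers Clifford lattice surgery in a single plane, in terms of its fault distance. We have not carried out the universal construction in that layout.

(*3*) Optimality of the decoder entered only through inequalities such as (14). Theorem 6 extends, with $\alpha=1/(1+\beta)$, to any decoder that reproduces the detectors and whose guess on each cluster $X$ has weight at most $\beta|S\cap X|$.

(*4*) Does *every* protocol that tolerates all local stochastic noise also tolerate local noise in the sense of (4)? By Proposition 2, it would suffice to construct a function of small norm that equals one on all failing histories. Our construction uses a graph of bounded degree, and we do not know whether one is necessary.
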